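\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[all]{xy}
\newcommand{\A}{\mathbf{A}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\W}{\mathbb{W}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\ac}{ac}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ex}{Example}

\title{Thom's lemma and resolution of singularities by one toric morphism}
\author{Claude}
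\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finite set of polynomials which contains the variables, and is closed under derivatives and resultants, embeds the affine space as a Newton non-degenerate variety. This holds in any dimension, when the characteristic is zero or larger than the degrees. We deduce a constructive solution, in characteristic zero, of Teissier's problem of resolving singularities by one toric morphism without assuming resolution of singularities. The same polynomials describe the irreducible components of jet schemes. Together with their inverses, they form a generating sequence for all the divisorial valuations defined by these components.
\end{abstract}

\footnotetext{\textbf{2020 Mathematics Subject Classification.} 14E15, 14E18, 14M25, 13A18, 14T20.}

\section{Introduction}

Let $\A^n=\Spec R$, where $R=\K[x_1,\ldots,x_n]$ and $\K$ is an algebraically closed field. A set $\F\subset R$ of $N$ polynomials, including the variables, defines a closed embedding
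$$e_\F:\A^n\hookrightarrow \A^N,\qquad x\mapsto (f(x))_{f\in\F}.$$
A regular fan $\Sigma$ subdividing $\mathbb{R}_+^N$ defines a proper birational toric morphism $X_\Sigma\to\A^N$ with $X_\Sigma$ smooth. For a reduced subvariety $Y\subset\A^n$, we consider the strict transforms
$$\xymatrix{
\tilde Y \ar@{^{(}->}[r]\ar[d] & \tilde{\A}^n \ar@{^{(}->}[r]\ar[d] & X_\Sigma\ar[d]\\
Y \ar@{^{(}->}[r] & \A^n \ar@{^{(}->}[r]^{e_\F} & \A^N.}$$

\begin{defi}\cite{T2}
The embedding $e_\F$ is \emph{torific} for $Y$ if the torus of $\A^N$ meets every component of $Y$ and if, for some $\Sigma$, both $\tilde Y$ and $\tilde\A^n$ are smooth and transversal to the toric boundary.
\end{defi}

Teissier conjectured that such embeddings exist \cite{T1}. In \cite[Problem A]{T2} he also asks that the ideal of the singular subspace of $Y$ be generated by monomials, up to integral closure. He stresses that the real problem is to find the embedding \emph{without assuming embedded resolution}. Three kinds of results are known.

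\medskip
1) Torific embeddings have been constructed for special singularities, such as plane branches \cite{GT}, reduced curves \cite{FGM}, irreducible quasi-ordinary hypersurfaces \cite{GP} and surfaces of splice type \cite{CPS}.

\medskip
2) Tevelev \cite{Te2} proved that an embedded resolution of a projective variety is induced by a toric morphism; see also \cite{LQ}. This gives existence in the projective setting in characteristic zero. But the resolution has to be supplied by Hironaka's theorem, and the new coordinates are read from it.

\medskip
3) Mourtada \cite{Mo} proposed to find the embedding from generating sequences of the divisorial valuations attached to the jet schemes of $Y$. He constructed these sequences on $\A^2$. In dimension three, the graded algebra of a divisorial valuation need not be finitely generated \cite{CGP}.

\medskip
In this article we show that, in any dimension, the new coordinates can be computed directly from the equations. Say that a polynomial has \emph{level} $i$ if $x_i$ is the last variable that it involves. Given a finite set $\G$ of nonzero polynomials, start from the variables and the irreducible factors of the elements of $\G$. Whenever $f\ne g$ are present and have level $i$, and for each single $f$ of level $i$, add respectively the irreducible factors of
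$$\Res_{x_i}(f,g)\qquad\text{and}\qquad \partial f/\partial x_i .$$
The process stops. We call the result $\F$ the \emph{Thom closure} of $\G$. Suppose that the elements of $\G$ have degree at most $d$, and that the characteristic is zero or larger than $d^{2^{n-1}}$. We prove the following.

\begin{itemize}
\item The variety $e_\F(\A^n)$ is Newton non-degenerate, so one toric morphism principalizes the ideal generated by $\G$ (Theorem \ref{main}, Corollary \ref{explicit}).
\item If $\G=\{g\}$ with $g$ irreducible of level $n$ and not proportional to $x_n$, then $\F\setminus\{g\}$ defines a torific embedding for the hypersurface $g=0$ (Corollary \ref{explicit}).
\item Every irreducible component of a jet scheme of $V(\G)$ defines a valuation $v$ which is cut out by a toric divisor. The elements of $\F$ and their inverses generate $\gr_vR[\F^{-1}]$ (Theorem \ref{gen}, Corollary \ref{jets}).
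\end{itemize}

With a variant of the construction, we solve Problem A of \cite{T2} for every reduced affine variety in characteristic zero, with no use of any resolution theorem (Theorem \ref{teissier}). We also obtain, in characteristic zero, a formula for the log discrepancy of any divisorial valuation centered on $\A^n$ (Corollary \ref{disc}):
$$A(v)=\sum_{i=1}^n\ \max_{f\text{ of level }i}\big(v(f)-v(\partial f/\partial x_i)\big).$$

Two limitations should be stated. Our toric morphisms are isomorphisms over the intersection of $Y$ with the torus, but in general not over the whole smooth locus of $Y$; this is not required in Problem A. And we do not prove Teissier's conjecture in small characteristic, where Theorem \ref{main} is false (Example \ref{wild}). For recent work on resolution in large characteristic, see \cite{PS}.

Sets of polynomials closed under derivation and elimination come from real geometry. Thom's lemma says that their sign conditions define connected sets \cite[\S\S 2.5, 9.1]{BCR}, and the elimination step is that of cylindrical decomposition \cite{Co}. Such sets are used for Zariski equisingularity in \cite{PP}, and over real closed valued fields in \cite{AL}. Roots of derivatives are the usual centers in cell decompositions over henselian fields \cite{Fl}, and Lemma \ref{thom} is a form of that idea. Induction through a fibration in curves is the method of Jung, Abramovich--de Jong \cite{AdJ} and Bogomolov--Pantev \cite{BP}. The numbers $v(f)-v(f')$ occur in the theory of key polynomials \cite{NS}. What we add is that Thom's closure condition forces all the initial degenerations to be smooth as schemes. The gluing of local solutions is then done by a fan.

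We assume some familiarity with toric varieties and arc spaces, for which we refer to \cite{AGS} and \cite{ELM}.

\section{Initial degenerations}

Let $T=(\K^*)^N$ have coordinates $y_1,\ldots,y_N$, and let $Z\subset T$ be an irreducible closed subvariety of dimension $d$. For $w\in\mathbb{Z}^N$ set
$$\mathcal{A}_w=\K\big[t,(t^{-w_1}y_1)^{\pm1},\ldots,(t^{-w_N}y_N)^{\pm1}\big]\subset\OO(Z)[t^{\pm1}].$$
Then $\mathcal{Z}_w=\Spec\mathcal{A}_w$ is a closed subvariety of $T\times\A^1$, flat over $\A^1$. Its scheme-theoretic fibre at $t=0$ is the \emph{initial degeneration} $\ini_wZ\subset T$, defined by the $w$-initial ideal of $Z$. We say that $Z$ is \emph{non-degenerate} (or sch\"on) if $\ini_wZ$ is smooth or empty for every $w$.

We will use the following known result. See \cite{AGS} and \cite{AGM}, or \cite[Theorem 1.4]{Te1} together with \cite[Proposition 3.9]{HK}. Its proof does not use resolution of singularities, other than regular subdivision of fans.

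\begin{prop}\label{toric}
Let $Z$ be non-degenerate. There is a rational fan $\Sigma_Z$ subdividing $\mathbb{R}_+^N$ such that, for every regular subdivision $\Sigma$ of $\Sigma_Z$, the closure of $Z$ in $X_\Sigma$ is smooth and transversal to all the torus orbits.
\end{prop}

We now give a criterion for non-degeneracy in terms of points with values in series. Let $\Omega$ be an algebraic closure of $\K((t))$. Let $\ord$ be its valuation, with $\ord t=1$, and let $\mathfrak{m}$ be the maximal ideal of the valuation ring. For $a,b\in\Omega^*$ we write
$$a\sim b\qquad\text{if}\qquad \ord(a-b)>\ord a .$$
For points of $T(\Omega)$, the relation $\sim$ is understood coordinate by coordinate.

A finite extension $L\subset\Omega$ of $\K((t))$ has the form $\K((\tau))$. Put $A=\K[[\tau,s_1,\ldots,s_d]]$. Elements of $A[1/\tau]$ can be evaluated at any $s'\in\mathfrak{m}^d$. A unit $h$ of $A[1/\tau]$ is a power of $\tau$ times a unit of $A$. Hence
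\begin{equation}\label{unit}
h/h(0)\in1+(s_1,\ldots,s_d)A,\qquad\text{and}\qquad h(s')\sim h(0)\ \text{ for all }s'\in\mathfrak{m}^d .
\end{equation}

\begin{defi}\label{chart}
A \emph{chart} at $u\in Z(\Omega)$ is a point $\gamma\in Z(A[1/\tau])$, for some $L$, such that $\gamma(0)=u$ and:
\begin{enumerate}
\item[(i)] the images of the series $y_j(\gamma)/y_j(u)-1$ generate the maximal ideal of $A/\tau A=\K[[s_1,\ldots,s_d]]$;
\item[(ii)] every $u'\in Z(\Omega)$ with $u'\sim u$ equals $\gamma(s')$ for some $s'\in\mathfrak{m}^d$.
\end{enumerate}
\end{defi}

A chart remains a chart when $L$ is enlarged.

\begin{prop}\label{crit}
If there is a chart at every point of $Z(\Omega)$, then $Z$ is non-degenerate.
\end{prop}

\begin{proof}
Let $a$ be a closed point of $\ini_wZ$. Choose a branch through $a$ of a curve in $\mathcal{Z}_w$ on which $t$ is not identically zero. It gives a point $u\in Z(\Omega)$ with $y_j(u)\sim a_jt^{w_j}$ for all $j$. Let $\gamma$ be a chart at $u$.

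The ring $\mathcal{A}'=\mathcal{A}_w\otimes_{\K[t]}\K[[\tau]]$ is contained in $\OO(Z)\otimes_\K L$, so it is an excellent domain. Its completion $B$ at $a$ is therefore reduced, and $\tau$ is not a zero divisor in $B$. The quotient $B/\tau B$ is the complete local ring of $\ini_wZ$ at $a$. By (\ref{unit}), $\gamma$ induces a local homomorphism of $\K[[\tau]]$-algebras $\gamma^*:B\to A$. It is surjective by (i). It is enough to show that it is injective.

Let $b\in B$ be nonzero. Then $B[1/\tau b]\neq0$. A maximal ideal of this ring gives a prime $\mathfrak{q}\subset B$ with $\dim B/\mathfrak{q}=1$ and $\tau b\notin\mathfrak{q}$. The complete local domain $B/\mathfrak{q}$ is finite over $\K[[\tau]]$. So we obtain a local $\K[[\tau]]$-homomorphism $\varphi$ from $B$ to the valuation ring of a finite extension of $L$, with $\varphi(b)\ne0$.

The restriction of $\varphi$ to $\mathcal{A}'$ is a point $u'\in Z(\Omega)$ with $u'\sim u$. By (ii), $u'=\gamma(s')$ for some $s'$. Thus $\varphi$ and $h\mapsto(\gamma^*h)(s')$ agree on $\mathcal{A}'$, and hence on $B$ by continuity. It follows that $\gamma^*b\neq0$.
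\end{proof}

\begin{rem}\label{etale}
Since $\gamma^*$ is an isomorphism, any $d$ coordinates $y_j$ which suffice in (i) are \'etale coordinates on $\ini_wZ$ at $a$.
\end{rem}

\section{Non-degenerate embeddings from derivatives and resultants}

Write $R_i=\K[x_1,\ldots,x_i]$ and $\partial_i=\partial/\partial x_i$. Let $\F\subset R$ be a finite set of nonconstant polynomials containing $x_1,\ldots,x_n$, and let $\F_i$ be the set of its elements of level $i$. A \emph{monomial in $\F$} is a nonzero constant times a product of elements of $\F$.

Let $U_i\subset\A^i$ be the open set where no element of $\F_1\cup\cdots\cup\F_i$ vanishes. These elements embed $U_i$ as a closed subvariety of a torus, and we always use this embedding. We put $U=U_n$.

\begin{defi}\label{sys}
The set $\F$ is a \emph{Thom system} if the following holds for every $i$.
\begin{enumerate}
\item[(T1)] The set $\F_i$ can be ordered so that each $f\in\F_i$ divides a polynomial $G_f\in R_i$ for which $\partial_iG_f$ is a monomial in the predecessors of $f$ and the elements of lower level.
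\item[(T2)] Let $\Phi_i$ be the squarefree part of $\prod_{f\in\F_i}f$. Its leading coefficient and its discriminant with respect to $x_i$ vanish nowhere on $U_{i-1}$.
\end{enumerate}
In characteristic $p>0$ we also require $\deg_{x_i}G_f<p$. The system is \emph{closed under derivation} if one can take $G_f=f$ for all $f$.
\end{defi}

The extra freedom in the choice of $G_f$ is needed only in Section \ref{s4}. In a Thom closure we identify proportional polynomials.

\begin{lem}\label{closure}
Let $\G$ be a finite set of nonzero polynomials of degree at most $d$, where $d\ge1$. Assume that the characteristic is zero or larger than $d^{2^{n-1}}$. Then the Thom closure $\F$ of $\G$ is a Thom system, closed under derivation. The elements of $\F_i$ have degree at most $d^{2^{n-i}}$.
\end{lem}

\begin{proof}
A derivative lowers the degree, and a resultant lowers the level. Moreover $\deg\Res_{x_i}(f,g)\le\deg f\cdot\deg g$. Finiteness and the degree bounds follow by descending induction on $i$. In particular $\deg_{x_i}f$ is invertible in $\K$ for $f\in\F_i$. Condition (T1) holds when $\F_i$ is ordered by degree in $x_i$.

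The leading coefficients of $f$ and $\partial_if$ are proportional. By induction on $\deg_{x_i}f$, they are monomials in the elements of lower level. By multiplicativity of the resultant, $\Res_{x_i}(f,\partial_if)$ is also such a monomial. The discriminant of $\Phi_i$ divides a product of resultants $\Res_{x_i}(f,\partial_if)$ and $\Res_{x_i}(f,g)$. This gives (T2).
\end{proof}

We first look at one variable. A \emph{disc} is a set $D=\{z\in\Omega\mid\ord(z-c)\ge\rho\}$, with center $c\in\Omega$ and radius $\rho\in\mathbb{Q}$. Roots are counted with multiplicity. We use the classical analogue of Rolle's theorem:

\begin{quote}
\emph{If a nonzero $g\in\Omega[z]$ has exactly $m$ roots in $D$, and $m$ is invertible in $\K$, then $g'$ has exactly $m-1$ roots in $D$.}
\end{quote}

To see this, reduce to $c=0$, $\rho=0$, and scale $g$ so that it has integral coefficients and nonzero reduction. The reduction has degree $m$, so its derivative has degree $m-1$.

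Let $\F$ be a Thom system and $b\in U_{i-1}(\Omega)$. For $f\in R_i$ write $f_b=f(b,z)\in\Omega[z]$. By (T2), $f_b\neq0$ for $f\in\F_i$. Let $S_b$ be the set of all the roots of these polynomials. It contains $0$.

\begin{lem}\label{thom}
\begin{enumerate}
\item If a disc $D$ meets $S_b$, then there is $f\in\F_i$ such that $f_b$ has exactly one root in $D$.
\item Let $z,z'\in\Omega\setminus S_b$ and $\rho=\max_{\alpha\in S_b}\ord(z-\alpha)$. Then $f_b(z)\sim f_b(z')$ for all $f\in\F_i$ if and only if $\ord(z-z')>\rho$.
\item We have $\rho=\max_{f\in\F_i}\big(\ord f_b(z)-\ord f_b'(z)\big)$. The maximum is attained by any $f$ such that $f_b$ has exactly one root in the disc with center $z$ and radius $\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Let $f$ be the first element of $\F_i$ such that $f_b$ has a root in $D$. By (T1), the derivative of $(G_f)_b$ has no root in $D$. By Rolle's theorem, $(G_f)_b$ has exactly one root in $D$. So does its factor $f_b$.

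2. If $\ord(z-z')>\rho$, then $z-\alpha\sim z'-\alpha$ for all $\alpha\in S_b$, and so $f_b(z)\sim f_b(z')$. Otherwise, the disc with center $z$ and radius $\ord(z-z')$ meets $S_b$. Take $f$ such that $f_b$ has a single root $\alpha$ in this disc. Then
$$\frac{f_b(z')}{f_b(z)}\sim\frac{z'-\alpha}{z-\alpha}=1+\frac{z'-z}{z-\alpha}.$$
The last fraction has order $\le0$, so $f_b(z')\not\sim f_b(z)$.

3. The quotient $f_b'(z)/f_b(z)$ is the sum of the $1/(z-\alpha)$ over the roots $\alpha$ of $f_b$. Each term has order at least $-\rho$. For $f$ as in the statement, which exists by part 1, exactly one term has order $-\rho$.
\end{proof}

For an irreducible subvariety $Y\subset\A^n$ meeting $U$, let $Y_i$ be the closure of its projection to $\A^i$, and put $Z_i=Y_i\cap U_i$.

\begin{defi}\label{adapt}
Such a subvariety $Y$ is \emph{adapted} to $\F$ if, for every $i$, one of the following holds.
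\begin{enumerate}
\item[(a)] $Y_i=Y_{i-1}\times\A^1$.
\item[(b)] The map $Z_i\to Z_{i-1}$ is finite and \'etale, and $Y_i\subset\{G=0\}$ for some $G\in R_i$ such that $\partial_iG$ is a monomial in $\F$. In characteristic $p>0$ we require $\deg_{x_i}G<p$.
\end{enumerate}
\end{defi}

The space $\A^n$ itself is always adapted. We can now prove the central result of the article.

\begin{theo}\label{main}
Let $\F$ be a Thom system and let $Y$ be adapted to $\F$. Then $Y\cap U$ is non-degenerate in the torus of $\A^N$. In particular, $U$ is non-degenerate.
\end{theo}

\begin{proof}
By Proposition \ref{crit}, it is enough to construct a chart at every point $u\in Z_i(\Omega)$. We use induction on $i$, the case $i=0$ being trivial. Write $u=(b,z_0)$ with $b\in Z_{i-1}(\Omega)$. Let $\beta\in Z_{i-1}(A[1/\tau])$ be a chart at $b$, where $A=\K[[\tau,s]]$ and $s=(s_1,\ldots,s_d)$. Enlarging $L$, we may assume that $z_0\in L$.

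We use Abhyankar's lemma \cite[XIII, 5.3]{SGA}: a connected Galois \'etale cover of $\Spec A[1/\tau]$ whose degree $m$ is invertible in $\K$ is obtained by adjoining $\tau^{1/m}$. Consequently a finite \'etale cover becomes trivial after enlarging $L$, provided that the characteristic is zero or that its connected components have degree less than $p$.

\medskip
\underline{Case (a).} By (T2), the polynomial $\Phi_i(\beta,z)$ has invertible leading coefficient and discriminant, so it defines a finite \'etale cover. In characteristic $p$, the irreducible factors of $\Phi_i$ have degree less than $p$ in $x_i$. We may therefore assume that the roots $\alpha_1,\ldots,\alpha_r$ of $\Phi_i(\beta,z)$ lie in $A[1/\tau]$. Their differences are units. For $f\in\F_i$, the polynomial $f(\beta,z)$ is a unit times a product $\prod_j(z-\alpha_j)^{m_j}$.

Put $e_j=z_0-\alpha_j(0)\in L^*$, and number the roots so that $\rho=\ord e_1$ is maximal. With a new variable $\sigma$, set
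$$\zeta=\alpha_1+e_1(1+\sigma),\qquad\gamma=(\beta,\zeta).$$
Then $\gamma(0)=u$. By (\ref{unit}) we have $\alpha_1-\alpha_j\in(e_j-e_1)(1+(s)A)$. Since $\ord e_j\le\ord e_1$, it follows that
\begin{equation}\label{factor}
\frac{\zeta-\alpha_j}{e_j}\in1+\frac{e_1}{e_j}\,\sigma+(s)A\ \subset\ 1+(s,\sigma)A[[\sigma]].
\end{equation}
So all the $f(\gamma)$ are units, and $\gamma$ is a point of $Z_i$ with values in $A[[\sigma]][1/\tau]$.

We check condition (i) of Definition \ref{chart}. By Lemma \ref{thom}.1, there is $f\in\F_i$ such that $f_b$ has exactly one root in the disc with center $z_0$ and radius $\rho$. The ratio $e_1/e_j$ has order zero for this root, and positive order for the other roots of $f_b$. By (\ref{factor}),
$$f(\gamma)/f(u)\equiv1+c\,\sigma\pmod{(\tau,s)},\qquad c\in\K^* .$$
Together with (i) for $\beta$, this gives (i) for $\gamma$.

We check (ii). Let $u'=(b',z')\in Z_i(\Omega)$ satisfy $u'\sim u$. Then $b'\sim b$, so $b'=\beta(s')$ for some $s'$. Put $z''=\zeta(s',0)$. By (\ref{unit}), $(b',z'')\sim u\sim(b',z')$. Now $\alpha_1(s')\in S_{b'}$ and $z''-\alpha_1(s')=e_1$. So Lemma \ref{thom}.2, applied over $b'$, shows that $\sigma'=(z'-z'')/e_1$ lies in $\mathfrak{m}$. We get $u'=\gamma(s',\sigma')$.

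\medskip
\underline{Case (b).} Since $\partial_iG$ is a monomial, $G$ does not vanish identically on any fibre over $U_{i-1}$. So $Z_i\to Z_{i-1}$ has degree at most $\deg_{x_i}G$, and we may assume that its pull-back by $\beta$ is trivial. Let $\gamma=(\beta,\zeta)$ be the section with $\gamma(0)=u$. Condition (i) is inherited from $\beta$.

Let $u'=(b',z')\in Z_i(\Omega)$ satisfy $u'\sim u$. As above, $b'=\beta(s')$, and $z''=\zeta(s')$ satisfies $(b',z'')\sim(b',z')$. Both $z'$ and $z''$ are roots of $G_{b'}$. If they were distinct, the smallest disc containing them would contain a root of $G_{b'}'$, by Rolle's theorem. Such a root lies in $S_{b'}$, which contradicts Lemma \ref{thom}.2. Hence $u'=\gamma(s')$.
\end{proof}

\begin{cor}\label{explicit}
Let $\G$ and its Thom closure $\F$ be as in Lemma \ref{closure}, with $\G$ nonempty.
\begin{enumerate}
\item For the embedding $e_\F$ there is a regular fan $\Sigma$ with the following properties. The variety $\tilde\A^n$ is smooth, the map $\tilde\A^n\to\A^n$ is an isomorphism over $U$, the complement of $U$ in $\tilde\A^n$ is a simple normal crossing divisor, and the ideal generated by $\G$ on $\tilde\A^n$ is invertible.
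\item Suppose that $\G=\{g\}$, with $g$ irreducible of level $n$ and not proportional to $x_n$. Then $\F\setminus\{g\}$ defines a torific embedding for $\{g=0\}$.
\end{enumerate}
\end{cor}

\begin{proof}
1. The elements of $\G$ are restrictions of monomials on $\A^N$. Take a regular $\Sigma$ which refines $\Sigma_U$ and the normal fan of the Newton polyhedron of these monomials. Apply Theorem \ref{main} and Proposition \ref{toric}.

2. No element of $\F_n$ has larger degree in $x_n$ than $g$. So $g$ divides no $\partial_nf$ with $f\in\F_n$, and $\F\setminus\{g\}$ is a Thom system. By (T2) for $\F$, the hypersurface is finite and \'etale over $U_{n-1}$, and there it avoids the zeros of the other elements of $\F_n$. So it is adapted to $\F\setminus\{g\}$, with $G=g$. Apply Theorem \ref{main} and Proposition \ref{toric} to the hypersurface and to $\A^n$, with a common regular subdivision.
\end{proof}

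\begin{ex}
In characteristic zero, let $g=(x_3^2-x_1x_2)^2-x_1^5$. This surface is Newton degenerate, since the initial form of $g$ for the weight $(1,1,1)$ is a square. We have $\partial_3g=4x_3q$, where $q=x_3^2-x_1x_2$. Up to sign,
$$\Res_{x_3}(g,q)=x_1^{10},\quad\Res_{x_3}(q,x_3)=x_1x_2,\quad\Res_{x_3}(g,x_3)=x_1^2(x_2^2-x_1^3).$$
The operations in level $2$ give nothing new. So $(x_1,x_2,x_3,\ x_2^2-x_1^3,\ x_3^2-x_1x_2)$ is a torific embedding into $\A^5$.
\end{ex}

\begin{ex}\label{wild}
In characteristic $p$, let $f=(x_2-x_1)^p-x_1^{2p-2}(x_2-x_1)$. Let $\F$ consist of $x_1$, $x_2$, $f$ and the polynomials $1+cx_1$ for $c\in\mathbb{F}_p^*$. Conditions (T1) and (T2) hold, but $\deg_{x_2}f=p$. Give these elements the weights $1,1,2p$ and $0$. The initial ideal of $U$ is generated by $(y_{x_2}-y_{x_1})^p$ and the $y_{1+cx_1}-1$. It is not radical. So the degree condition in Definition \ref{sys} cannot be relaxed.
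\end{ex}

\section{Torific embeddings of reduced varieties}\label{s4}

In this section the characteristic is zero. For a general $Y$, derivatives and resultants may vanish on components of $Y$, which would then miss the torus. We avoid this by multiplying by a general polynomial in one variable before we differentiate.

\begin{lem}\label{general}
Let $g\in\K[z]$ be squarefree of degree $\delta\ge1$, and let $c\in\K$. For a general polynomial $Q$ of degree $\delta$, the derivatives $(gQ)^{(j)}$, $0\le j\le2\delta$, are pairwise coprime. Moreover $Q(c)\ne0$, and $(gQ)^{(j)}(c)\ne0$ for $1\le j\le 2\delta$.
\end{lem}

\begin{proof}
We may assume that $g$ is monic. Put $M=2\delta$, and let $V$ be the space of polynomials of degree at most $\delta$. For $\xi\in\K$ consider the linear form $\ell_{j,\xi}(Q)=(gQ)^{(j)}(\xi)$ on $V$.

This form is nonzero for $1\le j\le M$ and every $\xi$. Indeed, write $g=\sum g_r(z-\xi)^r$. Then $\ell_{j,\xi}((z-\xi)^{j-r})=j!\,g_r$ whenever $0\le j-r\le\delta$. If $j\le\delta$, take $r\in\{0,1\}$ with $g_r\ne0$. If $j>\delta$, take $r=\delta$. This proves the last assertion.

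Let $0\le a<b\le M$. The determinant of $\ell_{a,\xi},\ell_{b,\xi}$ on the pair $z^\delta,z^{\delta-1}$ is a polynomial in $\xi$. Its coefficient of $\xi^{2M-1-a-b}$ is
$$\frac{M!}{(M-a)!}\cdot\frac{M!}{(M-b)!}\cdot\frac{a-b}{M}\neq0 .$$
So the two forms are independent for all but finitely many $\xi$, and they are never both zero. The set of pairs $(\xi,Q)$ with $\ell_{a,\xi}(Q)=\ell_{b,\xi}(Q)=0$ therefore has dimension less than $\dim V$. A general $Q$ is outside its projection.
\end{proof}

\begin{prop}\label{avoid}
Let $Y\subsetneq\A^n$ be reduced, with irreducible components $Y^1,\ldots,Y^r$. Let $\G$ be a finite set of polynomials, none of which vanishes identically on a component. After an affine change of variables, there is a Thom system $\F$ such that the elements of $\G$ are monomials in $\F$ and every $Y^a$ is adapted to $\F$.
\end{prop}

\begin{proof}
We construct $\F_n,\ldots,\F_1$ in this order. At the start of step $i$, the projection $\A^n\to\A^i$ has been chosen, so the closures $Y^a_i\subset\A^i$ are defined. We also have a finite set $\HH_i\subset R_i$ of pairwise nonproportional irreducible polynomials, such that:
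\begin{itemize}
\item no element of $\HH_i$ vanishes identically on any $Y^a_i$;
\item if $a\ne b$ and $Y_i^a\ne\A^i$, then $Y_i^b\not\subset Y_i^a$.
\end{itemize}
For $\HH_n$ we take the irreducible factors of the elements of $\G$. In step $i$ we make affine changes of $x_1,\ldots,x_i$ only, which do not affect the higher levels.

\medskip
\underline{Choice of the variable $x_i$.} Let $Y'$ be the union of those $Y^a_i$ which differ from $\A^i$. Choose a general point $o_a$ on each $Y^a_i$. No element of $\HH_i$ vanishes at $o_a$. The point $o_a$ lies on no $Y^b_i\ne\A^i$ with $b\neq a$, and it is either outside $Y'$ or a smooth point of $Y'$. So a general linear combination $P$ of generators of the ideal of $Y'$ has multiplicity at most one at each $o_a$.

Let $g$ be the squarefree part of $P\prod_{h\in\HH_i}h$. If this is constant, let $g$ be any polynomial of degree one instead. Then $g$ has multiplicity at most one at each $o_a$. Put $\delta=\deg g$. Choose the variables so that the direction of the $x_i$-axis is general, and let $\ell_a$ be the line through $o_a$ in this direction. Then:
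\begin{itemize}
\item $g$ has degree $\delta$ in $x_i$, with constant leading coefficient;
\item the restriction of $g$ to each $\ell_a$ is squarefree, by Bertini's theorem;
\item if $a\ne b$ and $Y^a_i$ has codimension at least two, then $\ell_b\cap Y_i^a=\emptyset$.
\end{itemize}

\medskip
\underline{Choice of $\F_i$.} Take $Q\in\K[x_i]$ satisfying Lemma \ref{general} on all the lines $\ell_a$, with $c=x_i(o_a)$. Translate $x_i$ so that $Q(0)=0$. Put $G=gQ$ and
$$\F_i=\{\partial_i^{2\delta-1}G,\ \ldots,\ \partial_i^2G,\ \partial_iG,\ x_i\}\cup\HH_i .$$
All these polynomials have level $i$, because $\HH_i$ consists of factors of $g$. None of them vanishes at any $o_a$. Condition (T1) holds for the order in which they are written: take $G_f=f$ for the derivatives, and $G_f=G$ for the other elements.

The product $\Psi=\prod_{j=0}^{2\delta-1}\partial_i^jG$ has constant leading coefficient, and it is squarefree on each $\ell_a$. So its discriminant $\Delta\in R_{i-1}$ does not vanish at the projection of any $o_a$. Let $\HH_{i-1}$ be the set of irreducible factors of $\Delta$. These will belong to $\F_{i-1}$, and $\Phi_i$ divides $\Psi$, so (T2) holds.

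The first condition on the data for step $i-1$ is now clear. For the second, suppose $Y^a_{i-1}\ne\A^{i-1}$. Then $Y^a_i\subset\{g=0\}$, so $Y^a_i\to Y^a_{i-1}$ is finite and surjective, and $Y^a_i$ has codimension at least two. Hence the projection of $o_b$ is not in $Y^a_{i-1}$ for $b\neq a$. This completes the construction.

\medskip
\underline{The components are adapted.} No element of $\F$ vanishes identically on $Y^a$, so $Y^a$ meets $U$. We show by induction on $i$ that $Z_i=Y^a_i\cap U_i$ is smooth and that (a) or (b) of Definition \ref{adapt} holds. This is clear if $Y^a_i=\A^i$.

Otherwise $Y_i^a\subset\{G=0\}$, and $\partial_iG\in\F$. Let $E$ be the part of $\{\Psi=0\}$ lying over $Z_{i-1}$. It is finite and \'etale over $Z_{i-1}$, hence smooth. The part $Z'$ of $Y^a_i$ lying over $Z_{i-1}$ is an irreducible component of $E$, hence a connected component. Each $f\in\F_i$ divides $\Psi$, so its zero set in $E$ is a union of connected components. As $f$ is not identically zero on $Z'$, it vanishes nowhere on $Z'$. Thus $Z_i=Z'$, which proves (b) and smoothness.
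\end{proof}

\begin{theo}\label{teissier}
Let $Y\subsetneq\A^n$ be a reduced subvariety over an algebraically closed field of characteristic zero. Let $J\subset\OO(Y)$ be an ideal which vanishes identically on no component, for instance the ideal of the singular subspace. Then, after an affine change of variables, there is a Thom system $\F$ such that $e_\F$ is torific for $Y$ and $J$ is generated by monomials in the coordinates of $\A^N$.
\end{theo}

\begin{proof}
Taking general linear combinations, we find generators of $J$ none of which vanishes identically on a component. Lift them to $R$. For each $a$, choose $q_a\in R$ which vanishes on all the components except $Y^a$. Choose distinct constants $c_a\in\K^*$, and put
$$h_0=\sum_aq_a,\qquad h_1=\sum_ac_aq_a .$$
Apply Proposition \ref{avoid} to the set formed by $h_0$, $h_1$ and the lifted generators. Then $J$ is generated by monomials. By Theorem \ref{main}, $U$ and all the $Y^a\cap U$ are non-degenerate.

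The function $h_1/h_0$ on $U$ is the restriction of a Laurent monomial $\chi$ on the torus. Choose a regular fan $\Sigma$ which refines $\Sigma_U$ and all the $\Sigma_{Y^a\cap U}$, and such that $\chi$ extends to a morphism $X_\Sigma\to\mathbf{P}^1$. By Proposition \ref{toric}, the strict transforms of $\A^n$ and of the $Y^a$ are smooth and transversal to the orbits. The strict transform of $Y^a$ lies in the fibre $\chi=c_a$. So the strict transforms of the components are disjoint, and their union $\tilde Y$ is smooth and transversal.
\end{proof}

\section{Jet schemes and generating sequences of divisorial valuations}

We return to a Thom system $\F$, in any characteristic allowed by Definition \ref{sys}. By a \emph{divisorial valuation} we mean a positive integer multiple $v=q\ord_E$ of the order along a prime divisor $E$ over $\A^n$. Its log discrepancy is $A(v)=q(k_E+1)$, where $k_E$ is the order of $dx_1\wedge\cdots\wedge dx_n$ along $E$. For a subring $S$ of the function field, we put
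$$\gr_vS=\bigoplus_{m\in\mathbb{Z}}\{h\in S\mid v(h)\ge m\}/\{h\in S\mid v(h)>m\}.$$
An irreducible cylinder $\W$ in the arc space of $\A^n$ defines the valuation $v_\W(h)=\min_{\gamma\in\W}\ord h(\gamma)$.

For a nonzero $w\in\mathbb{N}^\F$, consider the cylinder
$$\Cont^w(\F)=\{\gamma\in\K[[t]]^n\mid\ord f(\gamma)=w_f\ \text{ for all }f\in\F\}.$$
Let $\ac(\gamma)\in T$ be the tuple of the leading coefficients of the series $f(\gamma)$. If $\F$ is closed under derivation, each $\partial_if$ with $f\in\F_i$ is a monomial in $\F$, so it has a weight $w(\partial_if)$. We then put
$$\rho_i(w)=\max_{f\in\F_i}\big(w_f-w(\partial_if)\big).$$

\begin{theo}\label{gen}
The irreducible components of $\Cont^w(\F)$ are the sets $\W=\ac^{-1}(C)$, where $C$ runs over the components of the smooth variety $\ini_wU$. For each of them, the following holds.
\begin{enumerate}
\item The valuation $v=v_\W$ is divisorial, and $\gr_vR[\F^{-1}]\simeq\OO(C)$. This algebra is generated by the initial forms of the elements of $\F$ and their inverses.
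\item If $\F$ is closed under derivation, then
$$\operatorname{codim}\W=A(v)=\rho_1(w)+\cdots+\rho_n(w).$$
\end{enumerate}
\end{theo}

\begin{proof}
Let $\mathcal{U}\to\A^1$ be the degeneration of $U$ with weight $w$. It is flat with smooth fibres, by Theorem \ref{main}, so it is smooth. The arcs in $\Cont^w(\F)$ are exactly its sections over $\K[[t]]$, and $\ac(\gamma)$ is the value of the section at $t=0$.

The sections modulo $t^{m+1}$ which pass through $C$ form a tower of affine bundles over $C$, and they all lift to $\K[[t]]$. This irreducible variety maps onto the set of $m$-jets of $\W$. So $\W$ is irreducible, and $\ac:\W\to C$ is surjective. Since the components $C$ are disjoint, the sets $\W$ are the components of $\Cont^w(\F)$.

\medskip
1. The variety $C$ is a prime divisor of $\mathcal{U}$, with $\ord_Ct=1$. Let $h\in R[\F^{-1}]=\OO(U)$ be nonzero, and put $m=\ord_Ch$. The function $t^{-m}h$ is regular outside the other components of the special fibre. It restricts to a nonzero function $\bar h\in\OO(C)$. For $\gamma\in\W$ we have
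$$h(\gamma)\equiv\bar h(\ac(\gamma))\,t^m\pmod{t^{m+1}}.$$
Hence $v(h)=m$.

The group $\K^*$ acts on $\mathcal{U}$ by scaling $t$. It preserves $C$, and $\bar h$ has weight $-m$. So $h\mapsto\bar h$ defines an injective homomorphism $\gr_v\OO(U)\to\OO(C)$. It is surjective, because $C$ is closed in $T$ and the $\bar f$, for $f\in\F$, are the coordinates. The residue field of $v$ therefore has transcendence degree $n-1$, and $v$ is divisorial. Independence of the weight spaces also gives
\begin{equation}\label{gauss}
\ord_C\Big(\sum_jh_jt^j\Big)=\min_j\big(v(h_j)+j\big),\qquad h_j\in\OO(U).
\end{equation}

\medskip
2. Fix $u\in\W$ and put $a=\ac(u)$. The proof of Theorem \ref{main} selects one element $f_i\in\F_i$ in each level. By Lemma \ref{thom}.3, $v(f_i)-v(\partial_if_i)=\rho_i(w)$. By Remark \ref{etale}, the functions $t$ and $t^{-w_{f_j}}f_j$, for $j\le i$, are \'etale coordinates on the degeneration $\mathcal{U}_i$ of $U_i$ at the image of $a$. In particular,
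$$dt\wedge\frac{df_1}{f_1}\wedge\cdots\wedge\frac{df_n}{f_n}=\Big(\prod_i\frac{\partial_if_i}{f_i}\Big)\,dt\wedge dx_1\wedge\cdots\wedge dx_n$$
generates the canonical sheaf of $\mathcal{U}$ at $a$. So the log discrepancy of $\ord_C$ over $\A^n\times\A^1$ is $1+\sum\rho_i(w)$. Write $v=q\ord_E$. By (\ref{gauss}), $\ord_C$ is the monomial valuation with weights $(q,1)$ along $E\times\A^1$ and $\{t=0\}$. Its log discrepancy is thus $A(v)+1$. This proves $A(v)=\sum\rho_i(w)$.

To compute the codimension, take $m\ge\max_fw_f$. Let $J_i$ be the set of $m$-jets on $\A^i$ along which the elements of $\F_1\cup\cdots\cup\F_i$ have the same leading terms as along $u$. The coordinates above show that $\mathcal{U}_i\to\mathcal{U}_{i-1}$ is smooth at the image of $a$. So $J_i\to J_{i-1}$ is surjective. By parts 2 and 3 of Lemma \ref{thom}, each fibre is a coset of $t^{\rho_i(w)+1}\K[[t]]$ modulo $t^{m+1}$. Therefore $\dim J_n=\sum(m-\rho_i(w))$. This holds for every $a\in C$, and $\dim C=n$. So the $m$-jets of $\W$ form a variety of dimension $n(m+1)-\sum\rho_i(w)$.
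\end{proof}

\begin{cor}\label{jets}
Let $I\ne0$ be an ideal generated by monomials in $\F$, and let $m\ge0$. Every irreducible component of $\Cont^{\ge m+1}(I)$ is the closure of one of the sets $\W$ of Theorem \ref{gen}. If $\F$ is closed under derivation, then the $m$-th jet scheme of $V(I)$ has dimension
$$n(m+1)-\min_w\sum_{i=1}^n\rho_i(w),$$
where $w$ runs over the vectors of $\mathbb{N}^\F$ such that $\ini_wU\ne\emptyset$ and all the generators of $I$ have weight at least $m+1$.
\end{cor}

\begin{proof}
The set $\Cont^{\ge m+1}(I)$ is the preimage of the $m$-th jet scheme, so each of its components $V$ is an irreducible cylinder. No nonzero polynomial vanishes on all the arcs of a nonempty cylinder. Hence the orders $w_f=v_V(f)$ are finite, and $V\cap\Cont^w(\F)$ is dense in $V$. The order of $I$ is constant on $\Cont^w(\F)$, so this set is contained in $\Cont^{\ge m+1}(I)$. Thus $V$ is the closure of one of its components. The formula follows from Theorem \ref{gen}.
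\end{proof}

Conversely, every divisorial valuation is obtained in this way. The next statement extends the embedding theorem of \cite{Mo} to any dimension and to any finite number of valuations.

\begin{prop}\label{all}
Assume that the characteristic is zero, and let $v_1,\ldots,v_r$ be divisorial valuations centered on $\A^n$. There is a finite set $\G\subset R$ such that, for every Thom system $\F$ in which the elements of $\G$ are monomials:
\begin{enumerate}
\item each $v_j$ is one of the valuations of Theorem \ref{gen}, for the weight $w_j=(v_j(f))_{f\in\F}$;
\item if $\Sigma$ is a regular subdivision of $\Sigma_U$ containing the rays $\mathbb{R}_+w_j$, then the toric divisor of $\mathbb{R}_+w_j$ cuts the smooth variety $\tilde\A^n$ transversally, and $v_j$ is a multiple of the order along a component of the intersection.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to treat one valuation $v$ and to take the union of the sets $\G$. Choose $n-1$ rational functions of value zero whose residues are algebraically independent. Let $\G$ consist of their numerators and denominators, and of one nonzero $h\in R$ with $v(h)>0$.

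Extend $v$ to $\K(x_1,\ldots,x_n,t)$ by the right-hand side of (\ref{gauss}). The extension $\tilde v$ is nonnegative on $\OO(\mathcal{U})$. This ring contains the $n-1$ chosen functions and $t^{-v(h)}h$, whose residues are algebraically independent. So the center of $\tilde v$ is a component $C$ of the special fibre. Since $\mathcal{U}$ is smooth and $\tilde v(t)=1$, we get $\tilde v=\ord_C$. This proves part 1.

The center of $v$ on $X_\Sigma$ has its generic point in the orbit of the ray $\mathbb{R}_+w$. The $n-1$ chosen functions are Laurent monomials of weight zero, so they are regular along this orbit. The center of $v$ on $\tilde\A^n$ therefore has dimension $n-1$. With Proposition \ref{toric}, this proves part 2.
\end{proof}

\begin{cor}\label{disc}
In characteristic zero, every divisorial valuation $v$ centered on $\A^n$ satisfies
$$A(v)=\sum_{i=1}^n\ \max_{g\in R_i\setminus R_{i-1}}\big(v(g)-v(\partial_ig)\big).$$
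\end{cor}

\begin{proof}
Let $\F$ be the Thom closure of the set given by Proposition \ref{all}. For $g\in R_i\setminus R_{i-1}$, let $\F'$ be the Thom closure of $\F\cup\{g\}$. Let $\rho_j\le\rho_j'$ be the numbers attached to $v$ by these two systems. Both sums equal $A(v)$, so $\rho_j=\rho'_j$ for all $j$. Now $\partial_ig/g$ is an integral linear combination of the $\partial_if/f$ with $f\in\F'_i$. Hence $v(g)-v(\partial_ig)\le\rho_i'=\rho_i$. So the $i$-th maximum exists and equals $\rho_i$.
\end{proof}

\begin{ex}
In characteristic zero, the Thom closure of the cusp $f=x_2^2-x_1^3$ is $\{x_1,x_2,f\}$. For $w=(2,3,7)$, the initial degeneration is the subtorus $y_2^2=y_1^3$ of $(\K^*)^3$. So $\Cont^w(\F)$ is irreducible. We find $\rho_1=2$ and $\rho_2=\max(3,7-3)=4$, so its codimension is $6$. We recover the valuation, the generating sequence and the embedding $\A^2\hookrightarrow\A^3$ of the last example of \cite{Mo}.
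\end{ex}

In this example $\F$ already generates $\gr_vR$. By \cite{CGP}, no finite set can do so for every divisorial valuation in dimension three. Theorem \ref{main} shows that this is no obstacle to the program of \cite{Mo}, since non-degeneracy only concerns the torus, where the elements of $\F$ are invertible. The characteristic enters the proof of that theorem at two places, Rolle's theorem and Abhyankar's lemma. Both fail for additive polynomials such as the one in Example \ref{wild}, and an extension to small characteristic would need further coordinates to separate their roots.

\end{document}
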